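\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\g}{\gamma}
\newcommand{\kk}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\lap}{\lessapprox}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
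\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bm}{\mathbf m}
\newcommand{\bk}{\mathbf k}
\newcommand{\br}{\mathbf r}
\newcommand{\bfe}{\mathbf e}
\newcommand{\FL}{\mathcal FL}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\fS}{\mathfrak S}

\begin{document}

\title[Non-uniqueness for the focusing cubic fractional NLS]
{Non-uniqueness and the sharp well-posedness threshold for one-dimensional focusing cubic fractional nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the range of Sobolev spaces in which the focusing cubic fractional nonlinear Schr\"odinger equation on the real line is well-posed, for every order of dispersion $\al>1$, $\al\ne2$. Well-posedness is known in $H^s(\R)$ for $s\ge\frac{2-\al}4$. For every $s<\frac{2-\al}4$, we construct arbitrarily small data in $H^s(\R)$ with a continuum of distinct solutions, each of which is a strong limit of smooth solutions. Hence the solution map has no continuous extension below the threshold of the contraction argument. This is in contrast with the integrable case $\al=2$, where well-posedness holds in the whole subcritical range. For $1<\al<2$, we obtain non-uniqueness in $L^2(\R)$, although the mass is conserved and subcritical. The proof is based on an infinite chain of modulationally unstable wave packets, each of which triggers the next one through a six-wave resonance.
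\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The cubic fractional NLS at low regularity}
We consider the Cauchy problem for the focusing cubic fractional nonlinear Schr\"odinger equation (fNLS):
\begin{equation}\label{fnls}
\begin{cases}
i\dt u=|D|^\al u-|u|^2u\\
u|_{t=0}=u_0,
\end{cases}
\qquad (t,x)\in\R\times\R,
\end{equation}
where $D=-i\dx$ and $\al>1$. The case $\al=2$ is the cubic NLS, and $\al=4$ is the fourth-order NLS (4NLS). By the conservation of mass and energy, Schwartz data lead to global solutions in $C(\R;H^\infty)$, which we call smooth solutions. The basic question of the low regularity theory is for which $s$ this solution map extends continuously to $H^s(\R)$. Two indices are relevant:
\[
s_c=\frac{1-\al}2\qquad\text{and}\qquad s_*=\frac{2-\al}4>s_c .
\]
The first is given by scaling. The second is the regularity at which the self-interaction of a high frequency wave packet becomes of order one in unit time.

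Let us review what is known. For either sign of the nonlinearity, a contraction argument gives local well-posedness for $s\ge s_*$. This is due to Tsutsumi \cite{Ts} for $\al=2$, Cho-Hwang-Kwon-Lee \cite{CHKL} for $1<\al<2$, Seong \cite{S1} for $\al=4$, and Brun-Li-Liu-Zine \cite{BLLZ} for all $\al>2$. The last two works treat $s_*\le s<0$ and also prove global well-posedness; for $\al>2$ and $s\ge0$, the Strichartz estimates suffice. In a range below $s_*$, the solution map is not locally uniformly continuous \cite{CHKL,S1,BLLZ}. This rules out a contraction argument, but it does not rule out well-posedness. For $\al>2$, Choffrut-Pocovnicu \cite{CP} proved norm inflation when $s<\frac{1-2\al}6$. The gap
\begin{equation}\label{gap}
\frac{1-2\al}{6}\le s<\frac{2-\al}4
\end{equation}
was left open; see \cite[Remark 1.2]{BLLZ}.

There is evidence in favor of well-posedness below $s_*$. For $\al=2$, Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} used complete integrability to prove global well-posedness for all $s>s_c=-\frac12$ and for both signs. For $\al=4$, Seong \cite{S2} obtained a priori bounds and weak solutions for $-\frac34<s<-\frac12$, again for both signs; what was missing for well-posedness was an estimate for differences of solutions. See also Ifrim-Tataru \cite{IT} for global bounds for defocusing cubic equations with general dispersion relations.

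\subsection{Main results}
We show that no such difference estimate exists for \eqref{fnls}, unless $\al=2$.

\begin{theorem}[Non-uniqueness]\label{TM:main}
Let $\al>1$, $\al\neq2$, and $s<\frac{2-\al}4$. Then, there exist $u_0\in H^s(\R)$ of arbitrarily small norm and distributional solutions
\[
u^\zeta\in C([0,1];H^s(\R))\cap L^3_{\rm loc}([0,1]\times\R),\qquad \zeta\in\mathbb C,\ |\zeta|\le1,
\]
to \eqref{fnls}, all with initial data $u_0$, such that the following statements hold.
\begin{enumerate}
\item[(i)] Each $u^\zeta$ is the limit of a sequence of smooth solutions, both in $C([0,1];H^s(\R))$ and in $L^3_{\rm loc}([0,1]\times\R)$.
\item[(ii)] If $\zeta\ne\zeta'$, then $u^\zeta(t)\neq u^{\zeta'}(t)$ along a sequence of times $t\downarrow0$.
\end{enumerate}
\end{theorem}

Combined with \cite{CHKL,BLLZ}, this gives the sharp threshold.

\begin{corollary}[Sharp well-posedness]\label{COR:main}
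Let $\al>1$ and $\al\ne2$. Then, \eqref{fnls} is locally well-posed in $H^s(\R)$ if and only if $s\ge\frac{2-\al}4$. For $s<\frac{2-\al}4$, there is no neighborhood of the origin in $H^s(\R)$ and no $T>0$ for which the smooth solution map extends continuously, even with values in $\mathcal D'((0,T)\times\R)$.
\end{corollary}

In particular, the gap \eqref{gap} is closed in the focusing case, and the threshold for the focusing 4NLS is exactly $s=-\frac12$. For $1<\al<2$, we may take $s\ge0$ in Theorem \ref{TM:main}. The solutions $u^\zeta$ then conserve the mass, and \eqref{fnls} is ill-posed in the subcritical space $L^2(\R)$.

Let us describe the mechanism. The initial data is a sum of \emph{levels} at frequencies $N_1\ll N_2\ll\cdots$. Level $j$ consists of one wave packet and three very weak auxiliary waves, which all cross the origin at a time $t_j$, where $t_j\downarrow0$. When $s<s_*$, a packet can be small in $H^s$ and still be modulationally unstable, at a rate which is a positive power of $N_j$. By time $t_j$, it can therefore amplify a sideband by any prescribed power of $N_j$. At time $t_j$, the sideband, the auxiliary waves, and the packet of level $j-1$ take part in a six-wave resonance, which creates a tiny sideband on the packet of level $j-1$. This sideband is amplified in turn. Since $t_j\to0$, a perturbation placed at level $J$ reaches a fixed level in bounded time, with a size independent of $J$.

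There are two main difficulties. First, a packet remains unstable after its collision, and we cannot follow it perturbatively. We only confine it in phase space, and we decouple it from the lower levels by bilinear smoothing (Section \ref{SEC:dec}). Second, the resonant interaction is much smaller than many other effects of the collision. We have to show that none of those effects excites the instability (Section \ref{SEC:col}).

Several ideas come from earlier work. The instability is that of Benjamin-Feir \cite{BF}, and the use of NLS envelopes at high frequency follows \cite{CCT,CHKL}. We expand the unstable solution as in Grenier \cite{Gr}, and we treat the collision by multiphase geometric optics in the spirit of \cite{JMR,CDS}. The link between integrability and the vanishing of resonant coefficients is due to Zakharov-Schulman \cite{ZS}. The idea that errors may descend from arbitrarily small scales in finite time goes back to Lorenz \cite{Lo}. For the Navier-Stokes equations, non-uniqueness was derived from an instability in \cite{ABC} and from a lacunary inverse cascade in \cite{CoP}.

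\begin{remark}
The transfer between levels is proportional to the coefficient $\fS$ in \eqref{defS}. This coefficient vanishes identically when $\al=2$, in agreement with \cite{HKV}. The focusing sign is used for the instability. We make no claim on the defocusing equation.
\end{remark}

\begin{remark}
Non-unique generalized solutions of the periodic cubic NLS were constructed by Christ \cite{Ch} and, by convex integration, by Peng \cite{Pe}. The point of Theorem \ref{TM:main} is that the solutions are strong limits of exact smooth solutions of the unforced equation. No choice of a uniqueness class can therefore restore well-posedness.
\end{remark}

\subsection{Organization of the paper}
Section \ref{SEC:pre} contains notations and standard estimates. In Section \ref{SEC:dec}, we prove the decoupling estimate. In Section \ref{SEC:con}, we construct the initial data and the approximate solutions. In Section \ref{SEC:pf}, we prove Theorem \ref{TM:main}, assuming a description of one collision, which is established in Section \ref{SEC:col}.

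\section{Notations, function spaces, and preliminary estimates}\label{SEC:pre}

\subsection{Notations}
Fix $\al$ and $s$ as in Theorem \ref{TM:main}. We set $a(\xi)=|\xi|^\al$, $S(t)=e^{-ita(D)}$, and
\[
F(u)=|u|^2u,\qquad \cL_uf=2|u|^2f+u^2\cj f,\qquad E(u)=i\dt u-a(D)u+F(u).
\]
We write $P_A$ for the Fourier projection onto a set $A$, and $\|f\|_{\FL^p}=\|\ft f\|_{L^p}$. All time intervals have length at most one.

Let $\dl=\frac1{10}\min(\al-1,1)$. The other parameters are chosen in the following order:
\[
\g\ll_\al\dl,\qquad \eta\ll_\al\min(\g,s_*-s),\qquad q\gg_\al\eta^{-1},\qquad n\gg_\al q/\eta,\qquad \eps_0=\tfrac1{20}(2n+1)^{-3},
\]
where $q$ and $n$ are integers. We then choose a large number $b$ (Subsection \ref{SUB:res}) and finally a large odd integer $N_0$. We set $N_j=N_0^{q^j}$. When one level $j$ is under discussion, we write $N=N_j$ and $N_\pm=N_{j\pm1}$, and we mark other objects of level $j-1$ with a minus sign.

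The letter $C$ denotes constants depending only on $\al$. We take $q$ so large that $N_-^C\le N^{\eta/100}$ for each $C$ that occurs. Implicit constants in $\les$ may depend on $\al,s,\g,\eta,q,n,b$, but not on the level or on the parameters $J,\zeta$ of Section \ref{SEC:pf}. All estimates are for $N$ large. We write
\[
A\lap B\ \text{ if }\ A\les N^{C\eta}B,\qquad\qquad A\prec B\ \text{ if }\ A\les_\eps N^\eps B\ \text{ for every }\eps>0 .
\]

A function is \emph{negligible} if it is $O(N^{-M})$ in $H^M$ for every $M$. It is \emph{concentrated in} $|x-x_0|\prec R$ if it is negligible in the region $|x-x_0|\ge N^\eps R$ for every $\eps>0$. We define ``spectrum in $|\xi-k|\prec K$'' in the same way. A function $f$ has \emph{bandwidth $K$} with respect to a first order operator $\cD$, in a given region, if
\[
|\cD^lf|\prec N^{M_0}K^l\quad\text{there for all }l,\text{ with $M_0$ independent of }l.
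\]
We use this notion only for functions whose Schwartz seminorms are polynomially bounded in $N$. For these, $\dx$-bandwidth $K$ on $\R$ is equivalent to spectrum in $|\xi|\prec K$, and it implies $|\dx^lf|\prec K^l\|f\|_{L^\infty}$ up to a negligible error.

\subsection{Linear and bilinear estimates}
Let $s_+=\max(s_*,0)+\eta$. We define
\begin{gather*}
\|f\|_Y=N^{s_+}\big(\|f\|_{L^2}+N^{-1}\|\dx f\|_{L^2}\big),\qquad X=L^\infty_tY\cap L^4_tL^\infty_x,\\
\|u\|_{\cS}=\|u\|_{L^\infty_tL^2_x}+\|(i\dt-a(D))u\|_{L^1_tL^2_x}.
\end{gather*}
We recall from \cite{KPV} the estimates
\begin{equation}\label{kpv}
\big\||D|^{\frac{\al-2}4}S(t)f\big\|_{L^4_tL^\infty_x}+\big\||D|^{\frac{\al-1}2}S(t)f\big\|_{L^\infty_xL^2_t}\les\|f\|_{L^2}.
\end{equation}
The first of them, with Bernstein's inequality at low frequencies, gives $\|S(t)f\|_X\les\|f\|_Y$.

\begin{lemma}\label{LEM:bil}
Suppose that $|a'(\xi)-a'(\xi')|\ge g>0$ for $\xi\in A$ and $\xi'\in B$. Then,
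\begin{equation}\label{bil}
\|P_Au\cdot P_Bw\|_{L^2_{t,x}}\les g^{-1/2}\|u\|_\cS\|w\|_\cS .
\end{equation}
Moreover, for $u^\sharp\in\{u,\cj u\}$,
\begin{equation}\label{smooth}
\Big\|\int S(-t)P_B(u^\sharp f)\,dt\Big\|_{L^2}\les\big(g^{-1/2}\|u\|_\cS+\|P_{A^c}u\|_{L^\infty_{t,x}}\big)\|f\|_{L^2_{t,x}}.
\end{equation}
\end{lemma}

\begin{proof}
For free solutions, \eqref{bil} follows from Plancherel's theorem, since the map $(\xi,\xi')\mapsto(\xi+\xi',a(\xi)+a(\xi'))$ is at most two-to-one and has Jacobian at least $g$. The general case follows from Duhamel's formula. It bounds $\|u\cdot S(t)P_B\phi\|_{L^2_{t,x}}$, and \eqref{smooth} is the dual estimate.
\end{proof}

\subsection{Approximate solutions}\label{SUB:picard}
In the next lemma, it is important that the coefficient of $\|\Psi\|_{L^\infty}^2$ is exactly one.

\begin{lemma}\label{LEM:stab}
Let $\|f\|_{(N)}=\|f\|_{L^2}+N^{-2}\|\dx f\|_{L^2}$. Suppose that $\|\Psi\|_{L^\infty}+N^{-1}\|\dx\Psi\|_{L^\infty}\lap1$, and let $\Delta=v-\Psi$. As long as $\|\Delta\|_{(N)}\le N^{-2}$, we have
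\[
\tfrac d{dt}\|\Delta\|_{(N)}\le\big(\|\Psi\|_{L^\infty}^2+1\big)\|\Delta\|_{(N)}+\sqrt2\,\|E(v)-E(\Psi)\|_{H^1}.
\]
\end{lemma}

\begin{proof}
We have $\|\Delta\|_{L^\infty}\les N^{-1}$ and $|\operatorname{Im}(\cj f\cL_uf)|\le|u|^2|f|^2$. Apply the $L^2$ energy estimate to $\Delta$ and to $\dx\Delta$, using $\dx(F(v)-F(\Psi))=\cL_v\dx\Delta+(\cL_v-\cL_\Psi)\dx\Psi$.
\end{proof}

The Picard expansion of the solution with data $f$ is a sum over ternary trees. A leaf stands for $S(t)f$, and a vertex stands for $i\int_0^tS(t-t')(u_1\cj{u_2}u_3)dt'$. The \emph{Picard polynomial} of $f$ is the sum over the trees with at most $n$ vertices. If $t\|f\|_{\FL^1}^2\le\epsilon\le1$, each vertex gains a factor $O(\epsilon)$ in $\FL^1$ and in $H^1$. Thus the Picard polynomial $\Psi$ satisfies $\|E(\Psi)\|_{L^1_tH^1}\les\epsilon^n\|f\|_{H^1}$.

The singularity of $a$ at the origin produces slowly decaying tails. To avoid them, we use the sets
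\[
\cK(w)=2\Z+1+[-w,w].
\]
If $f$ has spectrum in $\cK(w)$, all terms of its Picard polynomial have spectrum in $\cK((2n+1)w)$. When $(2n+1)w\le\frac12$, we may therefore replace $a$ in these terms by a smooth function $\wt a$ which equals $a$ for $|\xi|\ge\frac12$. Let $\chi\in C_c^\infty((-2,2))$. By non-stationary phase, the kernel of $e^{-it\wt a(D)}\chi((D-k)/K)$ is concentrated in
\begin{equation}\label{kernel}
\begin{aligned}
&|x-a'(k)t|\prec K^{-1}+|t|K|k|^{\al-2}&&\text{if }|k|\ge1,\ K\le|k|/10,\\
&|x|\prec1+|t|K^{\al-1}&&\text{if }k=0,\ K\ge1 .
\end{aligned}
\end{equation}

\section{Decoupling a wave packet from the low frequencies}\label{SEC:dec}

The estimates of this section hold for unit time, however unstable the solution may be.

\subsection{Confinement in phase space}
For $k=0$ or $|k|\sim N$, set
\[
(K,\mu)=\begin{cases}(N^\g,1)&\text{if }k=0,\\ (N^{1-\frac\al2+\g},N^{s_*})&\text{if }|k|\sim N,\end{cases}
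\qquad \tn f_k=\mu\big\|(1+a_k)^{1/2}\ft f\,\big\|_{L^2},
\]
where
\[
a_k(\xi)=a(\xi)-a(k)-a'(k)(\xi-k)\sim(\xi-k)^2(|k|+|\xi|)^{\al-2}.
\]
Let $\Pi_k=\chi((D-k)/K)$, with $\chi=1$ on $[-1,1]$. We call $f$ a \emph{$k$-profile} if $\tn f_k\lap1$ and $(1-\Pi_k)f$ is negligible.

\begin{lemma}\label{LEM:conf}
Suppose that $u(t_0)$ is a $k$-profile and that $E(u)=\Pi_kf$ for $t\ge t_0$, with $\int\tn{\Pi_kf}_k\,dt\le N^{-\dl}$. Then, the following statements hold.
\begin{enumerate}
\item[(i)] $\|u\|_{\FL^1}+\tn u_k\les(1+\tn{u(t_0)}_k)^C$ and $\|u\|_\cS\lap\mu^{-1}$.
\item[(ii)] For $A=\{|\xi-k|\le K/2\}$ and $B=\{|\xi-k|\ge K\}$, the constant in \eqref{smooth} is $\lap N^{-5\dl\g}$. The same holds for any Fourier projection of $u$.
\item[(iii)] $u$ has spectrum in $|\xi-k|\prec K$.
\item[(iv)] Let $k\ne0$, $c=a'(N)$, $K^{-1}\le R\le N^{\frac{\al-1}2}$, and $t_0=N^\eta R/c$. Suppose that $u(t_0)$ is concentrated in $|x-a'(k)t_0|\prec R$, and that $|f|\le m(t)|u|$ with $\int m\,dt\le N^{-\dl}$. Then, $u$ is negligible in the region $|x-a'(k)t|\ge N^{-\eta/4}ct$.
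\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $M=\mu^2\|u\|_{L^2}^2$ and $M'=\mu^2\|a_k(D)^{1/2}u\|_{L^2}^2$. For $1\le\lambda\le N^\al$, the Cauchy-Schwarz inequality gives $\|u\|_{\FL^1}^2\les\lambda^{-\dl}(\lambda M+M')$. The mass $M$ changes by $o(1)$. Hence, if $\lambda$ is a large multiple of $(1+M(t_0))^{1/\dl}$, then
\[
\mathcal H=\lambda M+M'-\tfrac12\mu^2\|u\|_{L^4}^4\sim\lambda M+M'.
\]
Since $\mathcal H$ is a linear combination of the mass, momentum, and energy, only the forcing contributes to its derivative:
\[
|\dt\mathcal H|\les(\lambda+\tn u_k^2)\tn u_k\tn{\Pi_kf}_k .
\]
A continuity argument gives the first bound. The second follows from the equation.

(ii) We have $g\ges K(|k|+K)^{\al-2}$. By (i), both $g^{-1/2}\|u\|_\cS$ and
\[
\|P_{A^c}u\|_{\FL^1}\les\mu^{-1}\tn u_k\Big(\int_{A^c}a_k^{-1}d\xi\Big)^{1/2}
\]
are $\lap N^{-\g/2}$ if $k\neq0$, and $\lap N^{-\g(\al-1)/2}$ if $k=0$.

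(iii) Let $Q_l=P_{\{|\xi-k|>3^lK\}}$, $l\ge1$. Then $Q_{l+1}\Pi_k=0$ and $Q_{l+1}F((1-Q_l)u)=0$. Each remaining term in $Q_{l+1}F(u)$ contains a factor $Q_lu$ or its conjugate. By (i) and (ii),
\[
\|Q_{l+1}u\|_{L^\infty_tL^2}\le\|Q_{l+1}u(t_0)\|_{L^2}+N^{-4\dl\g}\|Q_lu\|_{L^\infty_tL^2}
\]
uniformly in $l$. Iteration gives (iii).

(iv) Let $\chi_+$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $l\ge1$, set
\[
\chi_l=\chi_+\big(|x-a'(k)t|/w(t)-2l\big),\qquad w(t)=N^{-\eta/2}ct .
\]
By (iii), we may replace $a_k(D)$ by $\mathcal B=a_k(D)\chi((D-k)/(N^\eta K))$, with a negligible error. We have
\[
\|[\mathcal B,\chi_l]\|_{L^2\to L^2}\les N^{\al-2+\eta}K/w(t),
\]
and the time integral of the right-hand side is $\lap K/N\le N^{-2\dl}$. The kernels of $\mathcal B$ and $\Pi_k$ are concentrated in $|x|\prec K^{-1}\le N^{-\eta/2}w(t)$. In the derivative of $\|\chi_lu\|_{L^2}^2$, the nonlinearity drops out, and $(\dt+a'(k)\dx)\chi_l\le0$. Therefore,
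\[
\|\chi_{l+1}u\|_{L^\infty_tL^2}\les N^{-\dl}\|\chi_lu\|_{L^\infty_tL^2}+O(N^{-\infty}).
\]
We iterate this bound, and then interpolate with the Sobolev bounds given by (iii).
\end{proof}

\subsection{The decoupling estimate}
We now split an approximate solution into a low frequency part, a packet, and a remainder. The terms that could amplify the remainder are moved into the equations for the first two parts.

\begin{proposition}\label{PROP:dec}
Let $v(t_0)=\ell_0+p_0+r_0$, where $\ell_0$ is a $0$-profile and $p_0$ is an $N$-profile. Suppose that $\|r_0\|_Y+\|E(v)\|_{L^1_tY}\le N^{-3\dl}$. Then, $v=\ell+p+r$ for $t\ge t_0$, where
\begin{equation}\label{lp}
E(\ell)=-\Pi_0\cL_\ell r,\qquad E(p)=-\Pi_N\cL_pr,\qquad(\ell,p)(t_0)=(\ell_0,p_0).
\end{equation}
Lemma \ref{LEM:conf}\,{\rm(i)--(iii)} applies to $\ell$ and to $p$, and on each interval $[t_0,t]$ we have
\begin{equation}\label{rbd}
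\|r\|_X\les\|r_0\|_Y+\|E(v)\|_{L^1_tY}+\|F(\ell+p)-F(\ell)-F(p)\|_{L^1_tY}\les N^{-3\dl}.
\end{equation}
In particular, $\|E(\ell)(t)\|_{H^1}\lap N^\g\|r(t)\|_{L^2}$, so that $\|E(\ell)\|_{L^1_tH^1}\le N^{-2\dl}$.
\end{proposition}

\begin{proof}
With $r=v-\ell-p$, \eqref{lp} is a closed system for $(\ell,p)$. It has a smooth solution as long as the $L^\infty$-norms stay bounded. We argue by continuity, assuming $\|r\|_X\le N^{-2\dl}$. As long as $\tn\ell_0+\tn p_N\lap1$, we have
\[
\tn{\Pi_0\cL_\ell r}_0\lap N^{\al\g/2}\|r\|_{L^2},\qquad\tn{\Pi_N\cL_pr}_N\lap N^\g\|r\|_{L^\infty}.
\]
Thus Lemma \ref{LEM:conf} applies, and it keeps these two norms under control. It also shows that multiplication by $\ell$ or $p$ has norm $\lap1$ on $Y$. The remainder satisfies
\begin{equation}\label{req}
\begin{split}
(i\dt-a(D))r={}&E(v)-\big(F(\ell+p)-F(\ell)-F(p)\big)\\
&-(1-\Pi_0)\cL_\ell r-(1-\Pi_N)\cL_pr+\mathcal R,
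\end{split}
\end{equation}
where $\mathcal R$ consists, up to conjugations, of terms $\ell pr$, $\ell r^2$, $pr^2$, and $r^3$.

Each term in $\cL_ur$ and in $N^{-1}\dx\cL_ur$ contains an undifferentiated factor $u$ or $\cj u$. Hence, by Lemma \ref{LEM:conf}\,(ii), the Duhamel integrals of the two projected terms in \eqref{req} are $\lap N^{-5\dl\g}\|r\|_{L^2_tY}$ in $L^\infty_tY$. The same bound holds in $L^4_tL^\infty_x$, by the Strichartz estimate and the Christ-Kiselev lemma \cite{CK}, since $2<4$.

By \eqref{bil}, Lemma \ref{LEM:conf}\,(iii), and Bernstein's inequality,
\begin{equation}\label{cross}
\|\ell p\|_{L^2_tY}+N^{-\g}\|\ell p\|_{L^2_tL^\infty_x}\les N^{s_+-\frac{\al-1}2}\|\ell\|_\cS\|p\|_\cS\lap N^{-5\dl}\|\ell\|_\cS ,
\end{equation}
up to negligible errors, and likewise for $\cj\ell p$. It follows that $\|\mathcal R\|_{L^1_tY}\le N^{-\dl}\|r\|_X$. All terms containing $r$ are thus absorbed, which gives the first inequality in \eqref{rbd}. The second follows from \eqref{cross}, and it closes the continuity argument.
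\end{proof}

\section{Construction of the initial data}\label{SEC:con}

\subsection{A six-wave resonance}\label{SUB:res}
For $b$ large, let $d>0$ be the solution of
\[
1+(1+d)^\al+b^\al=(b+d)^\al,\qquad\text{so that}\qquad d=\big(\tfrac2\al+o(1)\big)b^{1-\al}.
\]
Set $\bk=(\bk_0,\dots,\bk_3)=(1,-1-d,-b,-b-d)$, $\mathbf a_\nu=a(\bk_\nu)$, and $\br=(1,1,1,-1)$. Then $\br\cdot\bk=\br\cdot\mathbf a=0$. This is a resonance between the triples $(\bk_0,\bk_1,\bk_2)$ and $(\bk_3,0,0)$. Its coefficient will turn out to be
\begin{equation}\label{defS}
\fS=\sum_{0\le\nu<\nu'\le2}\frac2{\mathbf a_\nu+\mathbf a_{\nu'}-a(\bk_\nu+\bk_{\nu'})}-\sum_{\nu=0}^2\frac1{2\mathbf a_\nu}.
\end{equation}
For $\al=2$, one finds $\fS=-\frac12(\bk_0^{-1}+\bk_1^{-1}+\bk_2^{-1})^2=0$. We denote the standard basis of $\Z^4$ by $\bfe_0,\dots,\bfe_3$.

\begin{lemma}\label{LEM:res}
Let $\al>1$, $\al\ne2$, and let $b$ be sufficiently large. Then, $\fS>0$. Moreover, for $\bm\in\Z^4$ with $|\bm|_1\le2n+4$,
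\begin{enumerate}
\item[(i)] $\bm\cdot\bk=0$ if and only if $\bm\in\Z\br$;
\item[(ii)] $\bm\cdot\mathbf a=a(\bm\cdot\bk)$ if and only if $\bm\in\{0,\bfe_0,\bfe_1,\bfe_2,\bfe_3\}+\Z\br$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $b\to\infty$, we have
\[
\frac2{1+\mathbf a_1-d^\al}-\frac12-\frac1{2\mathbf a_1}=-\frac{(\mathbf a_1-1)^2}{2\mathbf a_1(1+\mathbf a_1)}+\big(\tfrac12+o(1)\big)d^\al .
\]
The other two pairs contribute $2/D_1-2/D_2$, where $D_1=1+b^\al-(b-1)^\al$ and $D_2=(b+1+d)^\al-b^\al-\mathbf a_1$. Both are $(1+o(1))a'(b)$. By the definition of $d$,
\[
D_2-D_1=(b+1+d)^\al-(b+d)^\al-b^\al+(b-1)^\al=(1+o(1))a''(b).
\]
Adding the last term $-\frac12b^{-\al}$, we obtain
\[
\fS=\big(\tfrac32-\tfrac2\al+o(1)\big)b^{-\al}-\big(\tfrac{\al^2}4+o(1)\big)d^2+\big(\tfrac12+o(1)\big)d^\al .
\]
The first term dominates if $\al>2$, and the last one dominates if $1<\al<2$. Hence $\fS>0$.

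For (i) and (ii), only the ``only if'' parts need a proof. Adding a multiple of $\br$, we may assume $m_3=0$, so that $-\bm\cdot\bk=m_2b+(m_1-m_0)+m_1d$. This gives (i). Suppose next that the identity in (ii) holds along a sequence $b\to\infty$. The terms of order $b^\al$ give $m_2=|m_2|^\al$, so $m_2\in\{0,1\}$.

If $m_2=0$, then $m_0+m_1(1+d)^\al=|m_1-m_0+m_1d|^\al$ along a sequence $d\to0$. Comparing values and first derivatives at $d=0$, we get $m_0+m_1=|m_1-m_0|^\al$, and either $m_1=0$ or $m_1-m_0=1$. Thus $\bm\in\{0,\bfe_0,\bfe_1\}$.

If $m_2=1$, then $(b+m_1-m_0+m_1d)^\al-b^\al$ is bounded, so $m_0=m_1$. The identity becomes $(b+m_1d)^\al-b^\al=m_1((b+d)^\al-b^\al)$. Strict convexity gives $m_1\in\{0,1\}$, that is, $\bm\in\{\bfe_2,\bfe_3+\br\}$.
\end{proof}

\subsection{The levels}
Fix $j\ge1$ and $N=N_j$. If $\al>2$, let $\kk=N^{(2-\al+\eta)/2}$. If $\al<2$, let $\kk$ be an even integer closest to this number. Set
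\[
\rho=\tfrac12a''(N)\kk^2\sim N^\eta,\qquad L=N^\eta/\kk,\qquad\be=N^{-10\al},\qquad c=a'(N).
\]
The packet will have intensity $\rho$, and $\kk$ will be its most unstable wave number.

Fix an even Schwartz function $\psi\ge0$ with $\psi(0)=1$, such that $\ft\psi\ge0$ is supported in $[-1,1]$. Then $\psi''(0)<0$, and $\psi<1$ away from the origin. The envelope $A$, its extent $R$, its effective length $\Lambda$, and a weight $\omega$ are defined as follows:
\[
\begin{array}{c|c|c|c|c}
&A(y)&R&\Lambda&\omega(y)\\ \hline
\al>2&\psi(y/L)&L&L&\jb{y/R}\\
\al<2&\psi(y/R)\,\psi(L^{-1}\sin y)&N^\eta&RL&\jb{y/R}\jb{L^{-1}\sin y}
\end{array}
\]
For $\al<2$ we have $L\ll1$, and the periodic repetition serves to keep the spectrum near $2\Z$. In both cases, $R\ge N^\eta$ and $\int\omega^{-2}dy\sim\Lambda=N^{\frac{\al-2}2+O(\eta)}$. The collision will take place in a time window of half-length
\[
h=N^\eta R/c\lap N^{-10\dl}.
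\]

\begin{lemma}\label{LEM:tune}
There exist $k_0=N$ and $k_\nu=N\bk_\nu+O(\kk+N_-)$, $\nu=1,2,3$, all in $\cK(3\eps_0)$, such that
\begin{equation}\label{tune}
k_0+\kk+k_1+k_2-k_3=2N_-+\kk_-,\qquad a(k_0)+c\kk+a(k_1)+a(k_2)-a(k_3)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By the implicit function theorem, \eqref{tune} determines $k_1$ and $k_3$, with the stated size, as functions of $k_2=-bN+O(1)$. We have
\[
\frac{dk_1}{dk_2}=-\frac{a'(\bk_2)-a'(\bk_3)}{a'(\bk_1)-a'(\bk_3)}+o(1)\qquad\text{as }N\to\infty.
\]
The main term is nonzero, and it is smaller than $\eps_0/4$ in modulus for $b$ large. Let $k_2$ run through consecutive odd integers. After $O(1)$ steps, $k_1\in\cK(\eps_0)$. The first equation then gives $k_3\in\cK(3\eps_0)$.
\end{proof}

Define the exponent $\tau_0=\frac{63}2\al+O(\eta)$, which is independent of $j$, by $N^{-\al}\be^3\rho^{1/2}\Lambda/c\sim N^{-\tau_0}$. We set
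\begin{equation}\label{defT}
T=\big(q(\tau_0+\eta)-\eta\big)\log N,\qquad t_j=T/\rho\prec N^{-\eta},
\end{equation}
and, for $\nu=0,\dots,3$,
\[
c_\nu=a'(k_\nu),\qquad y_\nu=x-c_\nu(t-t_j),\qquad\phi_\nu=k_\nu x-a(k_\nu)(t-t_j).
\]
The envelopes of the packet and of the auxiliary waves are $V_0=\rho^{1/2}A$ and $V_\nu=\be\psi(\cdot/R)$, $\nu=1,2,3$. Our initial data is
\begin{equation}\label{data}
u_0=\sum_{j\ge1}f_j,\qquad f_j=\sum_{\nu=0}^3V_\nu(y_\nu)e^{i\phi_\nu}\Big|_{t=0}.
\end{equation}
We write $u_0^{<j}=\sum_{j'<j}f_{j'}$. Each $f_j$ is a Schwartz function with spectrum in $\cK(4\eps_0)$, and $\|f_j\|_{H^s}\lap N^{s-s_*}$. Thus $u_0\in H^s$, and its norm is as small as we wish if $N_0$ is large.

\subsection{Modulational instability}
Given a weight $\varpi\ge\jb{y/R}$, we write $U=O_\varpi(m)$ if $|\partial_y^lU|\prec mL^{-l}\varpi^{-M}$ for all $l$ and $M$. The next lemma says that slowly varying changes of the envelope are not amplified, whereas a sideband with wave number $\kk$ grows like $e^{\rho t}$.

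\begin{lemma}\label{LEM:wkb}
Let $V=O_\varpi(m)$ with $m\le\rho^{1/2}$ and $|V|^2\le\rho+1$. Let $\nu\in\{0,\dots,3\}$ and $|\theta|e^T\le N^{-\eta/2}$, with $\theta=0$ if $\nu\ne0$. Then, there exists
\[
U(t,y)=\sum_{|\s|\le n}U_\s(t,y)e^{i\s\kk y},\qquad0\le t\le t_j,\qquad U(0,y)=V(y)(1+\theta e^{i\kk y}),
\]
such that $\|E(U(t,y_\nu)e^{i\phi_\nu})\|_{H^1}\les N^{C-\eta n/2}$. With $\epsilon=|\theta|e^{\rho t}$, we have
\[
U_0=Ve^{it|V|^2}+O_\varpi\big(m(N^{-\eta}+\epsilon)\big),\qquad U_\s=O_\varpi(m\epsilon)\quad(\s\ne0).
\]
If two such envelopes $V$ differ by $O_\varpi(m')$, then so do the corresponding $U_\s$. Finally, if $V=\rho^{1/2}A$, then
\begin{equation}\label{U1}
U_1(t_j)=\theta\rho^{1/2}G(A)+O_\omega\big(\rho^{1/2}\epsilon(N^{-\eta}+\epsilon)\big),
\end{equation}
where
\[
G(A)=Ae^{iTA^2}\Big(\cosh\lambda T+i(A^2-1)\frac{\sinh\lambda T}\lambda\Big),\qquad\lambda^2=2A^2-1 .
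\]
\end{lemma}

\begin{proof}
The equation for $U$ is $i\dt U=a_{k_\nu}(k_\nu+D)U-F(U)$. We replace the symbol by its Taylor polynomial of degree $n$ at $k_\nu$, which produces an acceptable error. On the harmonic $e^{i\s\kk y}$, this polynomial acts as $\s^2\rho+B_\s$, where the differential operator $B_\s$ maps $O_\varpi(1)$ to $O_\varpi(\rho N^{-\eta})$. Indeed, $\kk L=N^\eta$ and $\kk/N\le N^{-\eta}$.

Write $U=e^{it|V|^2}(V+W)$. The harmonics of $W$ should satisfy
\begin{equation}\label{Weq}
i\dt W_\s-(\s^2\rho-|V|^2)W_\s+V^2\cj{W_{-\s}}=e^{-it|V|^2}B_\s\big(e^{it|V|^2}(V+W)_\s\big)-\mathcal Q_\s,
\end{equation}
where $\mathcal Q=2V|W|^2+\cj VW^2+F(W)$. For fixed $y$, the left-hand side is a linear system of ODEs for $(W_\s,\cj{W_{-\s}})$. Its propagator has norm at most $e^{|V|^2t}\les e^{\rho t}$. For $\s=0$, the matrix of the system is nilpotent, and the norm is $\les1+\rho t$. Since $\rho t\prec1$, each $y$-derivative of the propagator, or of $e^{it|V|^2}$, costs a factor $\prec L^{-1}$.

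We expand $W=\sum_{1\le l+l'\le n}W^{l,l'}$, where $l$ is the degree in $(\theta,\cj\theta)$ and $l'$ is the degree in the operators $B_\s$. We solve \eqref{Weq} degree by degree, with $W^{1,0}(0)=\theta Ve^{i\kk y}$ and all other initial values zero. The term $W^{l,l'}$ has only harmonics $|\s|\le l$. In particular, the terms with $l=0$ do not grow exponentially. For $l\ge1$, we use $\int_0^te^{\rho(t-t')}e^{l\rho t'}dt'\le te^{l\rho t}$. By induction,
\[
W^{l,l'}_\s=O_\varpi\big(m\epsilon^lN^{-\eta l'}\big).
\]
The error consists of terms of total degree greater than $n$, and this gives the bound on $E$. The same induction applies to differences. Lastly, if $V=\rho^{1/2}A$ and $\s=1$, the matrix of the system is
\[
i\rho\begin{pmatrix}A^2-1&A^2\\-A^2&1-A^2\end{pmatrix},
\]
whose square is $\rho^2\lambda^2$. Exponentiating it gives \eqref{U1}.
\end{proof}

The construction only multiplies derivatives of $V$ and $\cj V$ by smooth functions of $V$. This has two consequences. For $V=V_\nu$, $\nu\ne0$, the bounds hold with $R$ in place of $L$. For $V=V_0$ and $\al<2$, each $U_\s$ is a function of $(y/R,y)$ which is $\pi$-periodic in the second variable, with derivatives in the first variable costing $\prec1$; its spectrum therefore lies within $\prec R^{-1}$ of $2\Z$. Hence, for the envelopes in \eqref{data}, the waves $Ue^{i\phi_\nu}$ have spectrum in $\cK(4\eps_0)$, up to negligible errors.

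\begin{lemma}\label{LEM:lap}
Let $\Phi(y)=\prod_{\nu=1}^3\psi\big(c_\nu y/(cR)\big)$ and $\cI=\int G(A(y))\Phi(y)\,dy$. Then, $|\cI|\sim\Lambda e^TT^{-1/2}$ if $\al>2$, and $|\cI|\sim\Lambda e^TT^{-1}$ if $\al<2$.
\end{lemma}

\begin{proof}
The propagator bound gives $|G(A)|\le Ae^{TA^2}$. Near $A=1$, we have
\[
G(A)=\big(\tfrac12+O(1-A)\big)\exp\Big((1+i)T-2(1+i)T(1-A)+O\big(T(1-A)^2\big)\Big)+O(1).
\]
If $\al>2$, substitute $y=Lz$ and apply Laplace's method at the non-degenerate maximum of $\psi(z)$, noting that $\Phi(0)=1$. If $\al<2$, first average over the periodic variable and rescale it by $L$ near $\pi\Z$. Up to an error $O(\Lambda e^TN^{-\eta/2})$, this gives
\[
\cI=\frac{RL}\pi\iint G\big(\psi(z_1)\psi(z_2)\big)\Phi(Rz_1)\,dz_1dz_2,
\]
and we apply Laplace's method in two variables. In both cases, the limiting complex Gaussian integral is nonzero.
\end{proof}

\subsection{The sideband amplitudes}
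Let
\[
\Theta(x)=(2\phi_0^-+\kk_-y_0^-)\big|_{t=0}=(2N_-+\kk_-)x+\Theta(0).
\]
The map $f\mapsto e^{i\Theta}\cj f$ sends the initial packet of level $j-1$ to its sideband. We define $\theta_1=1$ and, for $j\ge2$, we define $\theta_j$ by
\begin{equation}\label{theta}
\theta_{j-1}=-4i\,\fS\,e^{-i\Theta(0)}N^{-\al}\be^3\rho^{1/2}c^{-1}\,\cI\,\theta_j .
\end{equation}
This is possible by Lemmas \ref{LEM:res} and \ref{LEM:lap}. If we write $|\theta_j|e^T=N^{-\eta+o_j}$, then \eqref{defT} and \eqref{theta} give $o_j=o_{j-1}/q+o(1)$. Hence $o_j\to0$, and for $j$ large,
\begin{equation}\label{thsize}
|\theta_j|e^T=N^{-\eta+o(1)},\qquad N^{-32\al}\le|\theta_{j-1}|=N^{-\tau_0-\eta+o(1)}\le N^{-31\al}.
\end{equation}

For $|\zeta|\le1$, the approximate solution of level $j$ is
\[
\Psi=\Psi^\zeta=\Psi_*+\Psi_0+\Psi_1+\Psi_2+\Psi_3,\qquad 0\le t\le t_j-h.
\]
Here, $\Psi_*$ is the Picard polynomial of $u_0^{<j}$, and $\Psi_\nu=U^\nu(t,y_\nu)e^{i\phi_\nu}$ is given by Lemma \ref{LEM:wkb} with $V=V_\nu$, and with $\theta=\zeta\theta_j$ when $\nu=0$. By \eqref{kernel}, $\Psi_*$ is concentrated in $|x|\prec N_-^\al$, while $\Psi_\nu$ is concentrated in $|y_\nu|\prec R$. For $t\le t_j-h$, the product of two different summands is thus negligible. By our choice of $n$,
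\begin{equation}\label{Psi}
\|E(\Psi)\|_{L^1_tH^1}\le N_+^{-40\al},\qquad\int\|\Psi\|_{L^\infty}^2dt\le T+1 .
\end{equation}

\section{Non-uniqueness}\label{SEC:pf}

\subsection{Proof of the main theorem}
For $J$ large and $|\zeta|\le1$, let $v_J=v_J^\zeta$ be the smooth solution to \eqref{fnls} whose initial data is $\Psi^\zeta(0)$ at level $J$. This data is $u_0^{<J+1}$ plus a sideband of relative size $\zeta\theta_J$. By \eqref{thsize}, it converges to $u_0$ in $H^s$.

We remove the levels from $v_J$ one at a time. Set $v^{(J)}=v_J$. Given $v^{(j)}$, we apply Proposition \ref{PROP:dec} on $[0,1]$, with $\ell_0=u_0^{<j}$, with $p_0$ the packet of level $j$ (including its sideband if $j=J$), and with $r_0$ the sum of the auxiliary waves. We call the resulting low frequency part $v^{(j-1)}$. There is then $j_0$, independent of $J$ and $\zeta$, such that for $j_0\le j\le J$,
\begin{equation}\label{peel}
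v_J=v^{(j)}+\sum_{j<j'\le J}(p_{j'}+r_{j'}),\qquad\|E(v^{(j)})\|_{L^1_tH^1}\le N_+^{-2\dl},\qquad\|v^{(j)}\|_{L^\infty_tH^{\al/2}}\les N^C.
\end{equation}
By Lemma \ref{LEM:conf}, \eqref{kpv}, and \eqref{rbd},
\begin{equation}\label{tails}
\|p_j\|_{L^\infty_tH^s}\lap N^{s-s_*},\qquad\|p_j\|_{L^\infty_{t,x}}\lap1,\qquad\|p_j\|_{L^\infty_xL^2_t}\lap N^{-\al/4},\qquad\|r_j\|_X\les N^{-3\dl}.
\end{equation}

For $j<J$, the initial data of $v^{(j)}$ is $u_0^{<j+1}$, which does not depend on $\zeta$. Nevertheless, $v^{(j)}$ acquires the sideband $\zeta\theta_j$.

\begin{proposition}\label{PROP:prop}
If $j_0$ is sufficiently large, then for $j_0\le j\le J$,
\begin{equation}\label{hyp}
\|(v^{(j)}-\Psi^\zeta)(t_j-h)\|_{H^1}\le N^{-40\al}.
\end{equation}
\end{proposition}

We postpone the proof and first deduce the main results.

\begin{proof}[Proof of Theorem \ref{TM:main} and Corollary \ref{COR:main}]
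Fix $\zeta$ and $j$. By \eqref{peel}, the functions $v^{(j)}$, $J>j$, are bounded in $L^\infty_tH^{\al/2}$. Their time derivatives are bounded in $L^\infty_tH^{-\al/2}$, up to an error $N_+^{-2\dl}$ in $L^1_tL^2$. Moreover, if $\chi_M$ is a smooth cutoff to $|x|\ge M$, then
\[
\tfrac d{dt}\|\chi_Mv^{(j)}\|_{L^2}^2\les M^{-1}N^C+N^C\|E(v^{(j)})\|_{L^2}.
\]
By the Rellich and Arzel\`a-Ascoli theorems, this family is covered by finitely many balls of radius $O(N^CN_+^{-\dl})$ in $C_tL^2$. By interpolation, it is covered by finitely many sets of diameter $O(N^CN_+^{-\dl/2})$ in $C_tH^{1/4}$, which embeds in $C_tH^s\cap C_tL^3$. This diameter tends to $0$ as $j\to\infty$. By \eqref{tails}, the sum in \eqref{peel} also tends to $0$ in $C_tH^s\cap L^3_{\rm loc}$, uniformly in $J$.

Therefore, $\{v_J^\zeta\}_J$ is precompact in $C([0,1];H^s)\cap L^3_{\rm loc}$. Let $u^\zeta$ be the limit of a subsequence. It is a distributional solution with data $u_0$, and it satisfies (i).

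Let $\zeta\ne\zeta'$. At time $t_j-h$, we test $\Psi^\zeta-\Psi^{\zeta'}$ against $\Phi(y_0)e^{i(\phi_0+\kk y_0)}$. The harmonics $\s\ne1$ give negligible contributions, since $\kk L=N^\eta$. By \eqref{U1} and Lemma \ref{LEM:lap}, the result is $(\zeta-\zeta'+o(1))\theta_j\rho^{1/2}\cI$. Hence, for $j$ large,
\[
\|P_{[-2N,2N]}(\Psi^\zeta-\Psi^{\zeta'})(t_j-h)\|_{L^2}\ge N^{-1}.
\]
The projection onto $[-2N,2N]$ of the sum in \eqref{peel} is $O(N_+^{-3\dl})$ in $L^2$, by \eqref{tails} and Lemma \ref{LEM:conf}\,(iii). Using \eqref{hyp} and letting $J\to\infty$, we find that $u^\zeta(t_j-h)\ne u^{\zeta'}(t_j-h)$ for all large $j$. This proves (ii).

A continuous extension of the solution map to $u_0$ would force all $u^\zeta$ to agree on some interval $(0,T)$. Thus Corollary \ref{COR:main} follows.
\end{proof}

\subsection{From one level to the next}
The data $u_0^{<j}$ is a sum of five pieces: the four waves of level $j-1$, with indices $\nu=0,\dots,3$, and $u_0^{<j-1}$, with index $\nu=*$. Set
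\[
x_\nu=-c_\nu^-t_{j-1},\quad K_\nu=L_-^{-1}\quad(\nu\ne*),\qquad x_*=k_*^-=0,\quad K_*=N_-^\eta+L_-^{-1}.
\]
We say that a function is \emph{of lower type} if it is a sum of five Schwartz pieces, with polynomially bounded seminorms, where the $\nu$-th piece is concentrated in $|x-x_\nu|\prec R_-$ and has spectrum in $|\xi-k_\nu^-|\prec K_\nu$. The points $x_\nu$ are at distance at least $N_-^\eta R_-$ from each other. Since $L_-^{-1}=N_-^{-\eta}\kk_-$, such a function has no sideband on the packet of level $j-1$.

\begin{proposition}[Collision]\label{PROP:col}
Suppose that $v=v^{(j)}$ satisfies \eqref{hyp}, and let $t'=t_j+h$. Then,
\[
v(t')=\ell'+w_0'+w_1'+w_2'+w_3'+O_{H^1}(N^{-37\al}),
\]
where the following statements hold.
\begin{enumerate}
\item[(i)] $w'_\nu$ is concentrated in $|x-c_\nu h|\prec R$ and has spectrum in $|\xi-k_\nu|\prec\kk$. Moreover, $\|w_0'\|_{L^2}\lap N^{-s_*}$, and $\|w_\nu'\|_{L^2}\les\be N^\al$ for $\nu\ne0$.
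\item[(ii)] $\ell'$ has spectrum in $|\xi|\prec N_-$, and
\begin{equation}\label{seed}
\ell'=g'+\zeta\theta_{j-1}e^{i\Theta}\,\cj{u_0^{<j}}+O_{H^1}\big(N^{-\eta/3}|\theta_{j-1}|\big).
\end{equation}
Here, $g'$ is of lower type, has spectrum in $\cK(5(2n+1)^2\eps_0)$, and $\|g'-u_0^{<j}\|_{H^1}\le N^{-\eta/2}$.
\end{enumerate}
\end{proposition}

Note that $g'-u_0^{<j}$ may be far larger than the second term in \eqref{seed}. It is harmless because it is of lower type.

\begin{proof}[Proof of Proposition \ref{PROP:prop}]
For $j=J$, \eqref{hyp} follows from Lemma \ref{LEM:stab} and \eqref{Psi}, since $e^T\le|\theta_J|^{-1}\le N_+^{32\al}$. We now assume \eqref{hyp} at level $j$ and prove it at level $j-1$. Write $v=v^{(j)}$ and $\theta_-=\theta_{j-1}$. We first work on $[t',t'']$, where $t''=t_{j-1}-N_-^{-2\eta}$.

\smallskip\noindent
\textbf{Step 1: The perturbed lower levels.}
The pieces of $g'$ with $\nu\ne*$ have the form $\wt V_\nu(y_\nu^-)e^{i\phi_\nu^-}|_{t=0}$. In the notation of level $j-1$, we have $\wt V_\nu-V_\nu^-=O_{\jb{y/R_-}}(N^{-\eta/2})$. We apply Lemma \ref{LEM:wkb} at level $j-1$ to these envelopes, with $\theta=\zeta\theta_-$ for $\nu=0$. Up to a negligible error, the piece $\nu=*$ has spectrum in $\cK(6(2n+1)^2\eps_0)$, and we take its Picard polynomial. We start these five approximate solutions at time $t'$ instead of $0$, and we call them $\wt\Psi_\nu$. Let $\wt\Psi$ be their sum.

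By \eqref{kernel}, $\wt\Psi_*$ is concentrated in $|x|\prec N_-^{(\al-1)/2}$. Hence the five summands remain separated up to time $t''$. As in \eqref{Psi},
\begin{equation}\label{wPsi}
\|E(\wt\Psi)\|_{L^1_tH^1}\le N^{-40\al},\qquad\int_{t'}^{t''}\|\wt\Psi\|_{L^\infty}^2dt\le T_-+1 .
\end{equation}
By the difference estimate in Lemma \ref{LEM:wkb}, and since $t'\prec N^{-\eta}$, we also have
\begin{equation}\label{wPsi2}
\|\wt\Psi-\Psi^-\|_{L^\infty_tH^1}\le N^{-\eta/3},
\end{equation}
where $\Psi^-$ is the approximate solution of level $j-1$.

\smallskip\noindent
\textbf{Step 2: The rest of the resonant term.}
The function $\wt\Psi(t')$ contains the part of the second term in \eqref{seed} that comes from the packet. Let $z'$ be the part that comes from the other four pieces of $u_0^{<j}$. We define $z=\sum_{l=0}^nz_l$ by
\[
z_0=S(t-t')z',\qquad z_{l+1}=i\int_{t'}^tS(t-\tau)\sum_\nu\cL_{\wt\Psi_\nu}z_l\,d\tau .
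\]
The spectrum of $z'$ is within $O(N_-^{3/4})$ of the points $2k_0^--k_\nu^-$, $\nu\in\{*,1,2,3\}$. To the same accuracy, $\cL_{\wt\Psi_\nu}$ sends a frequency $\xi$ to $\xi$ or to $2k_\nu^--\xi$. Thus, up to a negligible error, $z_l$ has spectrum near points $\sum_\nu m_\nu k_\nu^-$ with $|\bm|_1\le2n+3$ and $\bm\equiv0,\bfe_1,\bfe_2$, or $\bfe_3$ modulo $2$. For these vectors, $\bm-\bfe_0\notin\Z\br$. By Lemma \ref{LEM:res}\,(i), the spectrum of $z_l$ stays at distance $\ges N_-$ from $k_0^-=N_-$.

We can therefore apply \eqref{smooth} to the term $\nu=0$, with $u=\wt\Psi_0$ and $g\sim N_-^{\al-1}$. This gains a factor $N_-^{-\al/4+C\eta}$. The other terms gain $\int\|\wt\Psi_\nu\|_{L^\infty}^2dt\le N_-^{-\eta/2}$. Hence $\|z_l\|_{L^\infty_tH^1}\les N_-^{C-\eta l/2}|\theta_-|$. Using \eqref{thsize} and \eqref{wPsi}, we obtain
\begin{equation}\label{zbd}
\|z\|_{L^\infty_tH^2}\les N_-^C|\theta_-|,\qquad\|E(\wt\Psi+z)\|_{L^1_tH^1}\le N^{-1}|\theta_-| .
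\end{equation}
By \eqref{seed}, we also have
\begin{equation}\label{init}
\|\ell'-(\wt\Psi+z)(t')\|_{H^1}\les N^{-\eta/3}|\theta_-| .
\end{equation}

\smallskip\noindent
\textbf{Step 3: The outgoing waves.}
For $\nu=1,2,3$, let $w_\nu$ solve \eqref{fnls} with $w_\nu(t')=w_\nu'$, and let $w=w_1+w_2+w_3$. By mass conservation and Lemma \ref{LEM:conf}, $w$ is $O(\be N^{3\al})$ in $Y\cap W^{1,\infty}$. By the decomposition $v=v^{(j-1)}+p_j+r_j$, we have $\|v\|_{L^\infty_tY}\les N^\al$ and $\|v\|_{L^4_tL^\infty_x}\lap1$. Hence $\|E(v-w)\|_{L^1_tY}\le N^{-\al}$. We apply Proposition \ref{PROP:dec} to $v-w$ on $[t',t'']$, with $(\ell_0,p_0)=(\ell',w_0')$. This gives
\begin{equation}\label{dec2}
v=\ell+p+w+r .
\end{equation}
After a translation in time, Lemma \ref{LEM:conf}\,(iv) confines $p,w_1,w_2,w_3$ to narrow cones around the rays $x=c_\nu(t-t_j)$. The function $\wt\Psi$ is concentrated in $|x|\prec N_-^\al$, outside these cones. Hence the product of any two of $\wt\Psi,p,w_1,w_2,w_3$ is negligible.

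Let $\mathcal M(t)=\sup_{[t',t]}\|\ell-\wt\Psi\|_{L^2}$. Apart from $E(v)$, each non-negligible term in $E(v-w)$ contains a factor $w_\nu$ and a factor $\ell-\wt\Psi$ or $r$. Each non-negligible term in $F(\ell+p)-F(\ell)-F(p)$ contains the factors $p$ and $\ell-\wt\Psi$. To the latter terms we apply \eqref{cross} with $\ell-\wt\Psi$ in place of $\ell$, noting that on $[t',t]$,
\[
\|\ell-\wt\Psi\|_\cS\lap\mathcal M(t)+\|r\|_X+N^{-40\al}.
\]
After absorbing the terms with $r$, \eqref{rbd} improves to $\|r\|_{X([t',t])}\les N^{-36\al}+N^{-3\dl}\mathcal M(t)$. Consequently,
\begin{equation}\label{Eell}
\|E(\ell)(t)\|_{H^1}\le N^{-35\al}+N^{-2\dl}\mathcal M(t).
\end{equation}

\smallskip\noindent
\textbf{Step 4: Conclusion.}
We apply Lemma \ref{LEM:stab} at level $j-1$ to $\Delta=\ell-\wt\Psi-z$. We use \eqref{wPsi}, \eqref{zbd}, \eqref{init}, and \eqref{Eell}, together with $\mathcal M(t)\les N_-^C|\theta_-|+\sup_{[t',t]}\|\Delta\|_{L^2}$. By Gronwall's inequality and \eqref{thsize},
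\[
\sup_{[t',t'']}\|\Delta\|_{(N_-)}\les N^{-\eta/3}|\theta_-|e^{T_-}\le N^{-\eta/3}.
\]
In particular, the smallness condition in that lemma remains valid throughout.

We next compare \eqref{dec2} with $v=v^{(j-1)}+p_j+r_j$. Projecting both onto $|\xi|\le N^{2\g}$, we get $\|v^{(j-1)}-\ell\|_{H^1}\le N^{-2\dl}$. Together with \eqref{wPsi2}, this yields $\|(v^{(j-1)}-\Psi^-)(t'')\|_{H^1}\le N^{-\eta/4}$. On the remaining interval $[t'',t_{j-1}-h_-]$, we have $\int\|\Psi^-\|_{L^\infty}^2dt\les1$. A last application of Lemma \ref{LEM:stab} gives
\[
\|(v^{(j-1)}-\Psi^-)(t_{j-1}-h_-)\|_{H^1}\les N_-^2N^{-\eta/4}\ll N_-^{-40\al},
\]
which is \eqref{hyp} at level $j-1$.
\end{proof}

\section{Analysis of a collision}\label{SEC:col}

In this section, we prove Proposition \ref{PROP:col}. We translate time so that the window $[t_j-h,t_j+h]$ becomes $[-h,h]$.

\subsection{Tree expansion}
Let $g=\Psi_*(-h)$. The class of functions of lower type is preserved by the products $g_1\cj{g_2}g_3$. By \eqref{kernel}, it is also preserved by $e^{-it\wt a(D)}$ for $|t|\le N^{-\eta/2}$. Thus $g$ is of lower type, and
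\begin{equation}\label{gu}
\|g-u_0^{<j}\|_{H^1}\le N^{-2\eta/3}.
\end{equation}
After negligible modifications, $g$ and the four functions $\Psi_\nu(-h)$ have spectrum in $\cK(5(2n+1)\eps_0)$. Their $\FL^1$-norms are $\lap1$, and $h\lap N^{-10\dl}$. By \eqref{hyp}, \eqref{peel}, and Lemma \ref{LEM:stab}, $v$ agrees on $[-h,h]$ with the Picard polynomial of their sum, up to $O_{H^1}(N^{-38\al})$. In this polynomial, we may replace $a$ by $\wt a$.

We expand by multilinearity, so that each leaf carries a label in $\{*,0,1,2,3\}$. A tree is \emph{pure} if all its leaves have the same label, and \emph{mixed} otherwise. Its \emph{degree} is the number of leaves labeled $1$, $2$, or $3$. Its \emph{mode} $\bm\in\Z^4$ counts the leaves labeled $0,\dots,3$, with a minus sign for conjugated leaves. We say that the tree is
\begin{itemize}
\item \emph{low} if $\bm\in\Z\br$,
\item \emph{of type $\nu$} if $\bm\in\bfe_\nu+\Z\br$,
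\item \emph{non-resonant} otherwise.
\end{itemize}
A vertex is called non-resonant if the subtree rooted at it is.

We write the term of a tree as $Ue^{i\bm\cdot\phi}$, where $\phi=(\phi_0,\dots,\phi_3)$. The amplitude $U$ has spectrum in $|\xi|\prec K'$, where $K'=\kk+N_-\le N^{1-4\dl}$. If the three subtrees at the root have amplitudes $U_{(1)},U_{(2)},U_{(3)}$, then
\begin{equation}\label{tree}
i\dt U+\Omega(D)U=-H,\qquad H=U_{(1)}\cj{U_{(2)}}U_{(3)},\qquad U(-h)=0,
\end{equation}
where $\Omega(\xi)=\sum m_\nu a(k_\nu)-\wt a(\sum m_\nu k_\nu+\xi)$. By Lemma \ref{LEM:res}, on the spectrum of $U$ we have $|\Omega|\sim N^\al$ for non-resonant trees, and $|\Omega|\prec cK'$ for the others. By \eqref{tune},
\begin{equation}\label{rphi}
\br\cdot\phi=(2N_-+\kk_-)x-\kk y_0 .
\end{equation}

\begin{lemma}\label{LEM:tree}
{\rm(i)} Low terms are concentrated in $|x|\prec R$, terms of type $\nu$ in $|x-c_\nu t|\prec R$, and non-resonant terms in $|x|+c|t|\prec R$. Mixed terms are negligible for $t\le-h/2$.

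{\rm(ii)} If a tree has degree $l$ and $m$ vertices, of which $m'$ are non-resonant, then for all $l'\ge0$,
\[
\|\dt^{l'}U\|_{\FL^1}\prec(cK')^{l'}\be^lN^{C\eta(m+1)}h^{m-m'}N^{-\al m'}.
\]
If the tree has leaves labeled $*$ and $0$, the same bound holds in $\FL^\infty$ with an extra factor $\Lambda/R$.
\end{lemma}

\begin{proof}
We argue by induction on the tree. For leaves, the claims follow from \eqref{kernel}. If the three subtrees at the root are all low, or all of the same type, then so is the tree, and $H$ is concentrated in the corresponding tube. Otherwise, $H$ is concentrated in the zone $|x|+c|t|\prec R$, where any two of the tubes intersect. This zone does not meet $|t|\ge h/2$. Hence mixed terms are negligible for $t\le-h/2$.

If the tree is low or of type $\nu$, Duhamel's formula and \eqref{kernel} show that $U$ stays in its tube, since $hK'N^{\al-2}+h(K')^{\al-1}\les R$. The time integral gives a factor $h$, and the time derivatives are bounded by \eqref{tree} and $h^{-1}\les cK'$.

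If the tree is non-resonant, repeated integration by parts in time gives
\begin{equation}\label{nonres}
U=-\sum_{0\le l'<M}(-i\dt)^{l'}\Omega(D)^{-l'-1}H+O\big(N^{C-3\dl M}\big)
\end{equation}
for every $M$. The boundary terms at $t=-h$ are negligible. The multiplier $\Omega^{-1}$ is smooth at scale $N$ near the spectrum of $H$, so it preserves concentration, and it gives a factor $N^{-\al}$.

For the $\FL^\infty$-bound, we put one leaf in $\FL^\infty$ and the others in $\FL^1$. If $\al>2$, we use $\|g\|_{\FL^\infty}\lap1=\Lambda/R$. If $\al<2$, we use $\|\Psi_0\|_{L^1}\lap\Lambda\lap\Lambda/R$.
\end{proof}

The trees of degree at least $4$ are $O_{H^1}(N^{-38\al})$, and the non-resonant terms are negligible at $t=h$. Among the trees of degree at most $3$, evaluated at $t=h$, we let $w_\nu'$ be the sum of the terms of type $\nu$, and $\ell'$ the sum of the low terms. We let $g'$ be the sum of the low terms of degree at most $2$.

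The $L^2$-bounds for $w_\nu'$, and the bound $\|g'-g\|_{L^2}\lap h$, follow by putting one leaf in $L^2$. Here, a tree of type $\nu\ne0$ has an auxiliary leaf, a tree of type $0$ has a leaf labeled $0$ or has degree $3$, and a low tree has a leaf labeled $*$. In view of \eqref{gu}, it remains to prove \eqref{seed} and the following lemma.

\subsection{Absence of sidebands}

\begin{lemma}\label{LEM:band}
The function $w_\nu'$ has spectrum in $|\xi-k_\nu|\prec\kk$, the function $\ell'$ has spectrum in $|\xi|\prec N_-$, and $g'$ is of lower type.
\end{lemma}

\begin{proof}
Call a tree \emph{neutral} if none of its subtrees has a mode in $\{0,\bfe_0,\dots,\bfe_3\}+(\Z\setminus\{0\})\br$. Each of these modes satisfies $|m_1|+|m_2|+|m_3|\ge2$. The trees in $g'$ have mode $0$ and degree at most $2$, and so they are neutral.

Let $Q=1-\sum m_\nu$ be the signed number of leaves labeled $*$. We claim that a neutral term with $Q\ne0$ is concentrated in the union of the five sets $|x-x_\nu|\prec R_-$. Indeed, one of the three subtrees also has $Q\ne0$, so that $H$ has this property by induction. The tree is low or non-resonant, because neutral trees of type $\nu$ have $Q=0$. The claim then follows from \eqref{nonres}, or from \eqref{kernel} and $h(K')^{\al-1}\le1$.

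This gives the spatial concentration of $g'$. For the spectra, the issue is that the fast waves might carry oscillations from one of the five pieces to another. We consider two cases.

\smallskip\noindent
\textbf{Case 1: $\al>2$.}
Here $\kk\le K_\nu$ and $K'\sim N_-$, so the claim on $\ell'$ is clear. All amplitudes have $\dt$-bandwidth $c\kk$. For pure trees, this follows from their spectrum and the equation, since $N_-^\al\le c\kk$. For mixed trees, it follows by induction on differentiating \eqref{tree} in time, since $U$ is negligible near $t=-h$.

Consider a term of type $\nu$, and write it as $U'e^{i\phi_\nu}$, with source $H'e^{i\phi_\nu}$. By \eqref{rphi}, $U'$ still has $\dt$-bandwidth $c\kk$. We rewrite its equation as
\begin{equation}\label{ell}
c_\nu DU'=\mathfrak m(D)(i\dt U'+H'),\qquad\mathfrak m(\xi)=\frac{c_\nu\xi\,\chi(10\xi/N)}{a(k_\nu+\xi)-a(k_\nu)},
\end{equation}
up to a negligible error. The kernel of $\mathfrak m(D)$ is bounded in $L^1$ and concentrated at scale $N^{-1}$. Suppose that, in some region and for some $K\ge\kk$, the function $f=H'$ satisfies
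\begin{equation}\label{joint}
|\dt^{l}\dx^{l'}f|\prec N^{M_0}(c\kk)^lK^{l'}\qquad\text{for all }l,l'.
\end{equation}
Then, by \eqref{ell} and induction on $l'$, so does $f=U'$, in a slightly smaller region and with a possibly larger $M_0$.

For $t\ge h/2$, the source $H'$ is either negligible or a product of three amplitudes of type $\nu$. Induction on the tree gives \eqref{joint} for $U'$ with $K=\kk$. This proves the claim on $w_\nu'$.

Next, fix one of the five pieces, with index $\nu'$. For every neutral tree, we show that $f=e^{-iQk_{\nu'}^-x}U$ satisfies \eqref{joint} with $K=K_{\nu'}$, for $|t|\le h$ and $|x-x_{\nu'}|\les N_-^{\eta/2}R_-$. This holds for leaves, and it is preserved by the product $H$, since $Q$ is additive with signs. It passes from $H$ to $U$ in each of the three cases:
\begin{itemize}
\item for trees of type $\nu$, by \eqref{ell}, since $Q=0$;
\item for non-resonant trees, by \eqref{nonres};
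\item for low trees, by Duhamel's formula, since the propagator commutes with $\dx-ik_{\nu'}^-$ and its kernel is concentrated in $|x|\prec1$.
\end{itemize}
The trees in $g'$ have $Q=1$, so $g'$ is of lower type.

\smallskip\noindent
\textbf{Case 2: $1<\al<2$.}
Here $K'\sim\kk$, so the claim on $w'_\nu$ is clear. Also, $K_\nu\sim L_-^{-1}$ for all five pieces. We use the vector field $\cD=\dx+c^{-1}\dt$, which is tangent to the path of the packet. Pure amplitudes with label $0$ have $\cD$-bandwidth $\rho/c$, and those with labels $1,2,3$ have $\cD$-bandwidth $R^{-1}$. Those with label $*$ have $\cD$-bandwidth $N_-$. Since $\cD$ commutes with the linear part of \eqref{tree}, and mixed terms are negligible near $t=-h$, all amplitudes have $\cD$-bandwidth $N_-$. By \eqref{rphi} and $\cD y_0=0$, so do all low terms $Ue^{i\bm\cdot\phi}$.

For neutral trees, we use instead $\cD_Q=\cD-iQk^-(x)$, where $k^-(x)$ is smooth and equal to $k_\nu^-$ for $|x-x_\nu|\le N_-^{\eta/2}R_-$. These operators satisfy the Leibniz rule for the product $H$. They commute with the linear part of \eqref{tree}: exactly if $Q=0$, and up to negligible errors if $Q\ne0$, by the concentration proved above. The same induction shows that neutral amplitudes have $\cD_Q$-bandwidth $L_-^{-1}$.

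It remains to pass from $\cD$ to $\dx$. For $t\ge h/2$, the source of a low term is either negligible or a product of three low terms. By induction, we may assume that it has the asserted spectrum. Outside this spectrum, the low term then solves the free equation up to a negligible error, so that $\cD$ acts on it as the multiplier $i(\xi-\wt a(\xi)/c)$. For $|\xi|\prec\kk$ and $|k|\les N_-$, we have
\[
|\xi-k|\les|\xi-k-\wt a(\xi)/c|+1 .
\]
Hence the part outside the asserted spectrum is negligible. We use this with $k=0$ for $\ell'$, and with $k=k_\nu^-$ for the $\nu$-th piece of $g'$.
\end{proof}

\subsection{The resonant term}
We finally prove \eqref{seed}. The trees in $\ell'-g'$ have degree $3$ and mode $\pm\br$, and so they have leaves labeled $*$ and $0$.

Each of them has a non-resonant vertex. To see this, note that if $\bm_1,\dots,\bm_4$ belong to $\{0,\bfe_0,\dots,\bfe_3\}$, then $\bm_1-\bm_2+\bm_3-\bm_4$ cannot be a nonzero multiple of $\br$, since $\br$ has three positive entries. By induction, a tree without non-resonant vertices has its mode in $\{0,\bfe_0,\dots,\bfe_3\}$.

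By Lemma \ref{LEM:band}, it suffices to estimate the errors in $\FL^\infty$ on $|\xi|\le N_-^2$; passing to $H^1$ then costs a factor $N_-^C$. By \eqref{thsize},
\begin{equation}\label{scale}
\be^3N^{-\al}h\Lambda/R\lap|\theta_{j-1}| .
\end{equation}
Hence, by Lemma \ref{LEM:tree}\,(ii), the trees with at least three vertices contribute $O_{H^1}(N^{-\dl}|\theta_{j-1}|)$.

A remaining tree has two vertices and mode $\br$. Its unconjugated leaves are $0,1,2$, and its conjugated leaves are $3$ and $*$. Write $\{0,1,2\}=\{\nu,\nu',\nu''\}$. For each pair $\{\nu,\nu'\}$, there are three possibilities for the inner vertex. They are listed below, with the limiting value of $N^{-\al}\Omega$ at that vertex:
\[
\begin{array}{c|c}
\text{inner vertex}&N^{-\al}\Omega\\ \hline
(\nu,\ \cj{*},\ \nu')&\mathbf a_\nu+\mathbf a_{\nu'}-a(\bk_\nu+\bk_{\nu'})\\
(\nu,\ \cj{3},\ \nu')&-2\mathbf a_{\nu''}\\
(*,\ \cj{\nu''},\ 3),\ \text{conjugated at the root}&\mathbf a_\nu+\mathbf a_{\nu'}-a(\bk_\nu+\bk_{\nu'})
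\end{array}
\]
Here we used $\br\cdot\bk=\br\cdot\mathbf a=0$. Each possibility occurs in four orderings. By the leading term of \eqref{nonres}, the total source at the root is $-4\fS N^{-\al}$ times the product of the five leaves, where $\fS$ is as in \eqref{defS}.

We replace the leaf $*$ by $g$, the amplitude of the leaf $\nu$ by $U^\nu(x-c_\nu t)$, where $U^\nu$ is now frozen at the collision time, and the propagator at the root by the identity. These replacements, and the approximation of $\Omega$, change the result by the left-hand side of \eqref{scale} times a factor
\[
\lap K'/N+\rho h+N_-^Ch\lap N^{-4\dl}.
\]
Therefore, by \eqref{rphi},
\begin{equation}\label{main}
\ell'-g'=-4i\,\fS N^{-\al}e^{i(2N_-+\kk_-)x}\,\cj{g(x)}\,\Gamma(x)+O_{H^1}\big(N^{-\dl}|\theta_{j-1}|\big),
\end{equation}
where
\[
\Gamma(x)=\int_\R e^{-i\kk(x-ct)}U^0(x-ct)\,U^1(x-c_1t)\,U^2(x-c_2t)\,\cj{U^3(x-c_3t)}\,dt .
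\]
We have extended the integral to $\R$, which is allowed since $g$ is negligible for $|x|\ge N_-^\al$.

We substitute $y=x-ct$. This shows that $\Gamma$ has $\dx$-bandwidth $R^{-1}$, so the main term in \eqref{main} has spectrum in $|\xi|\prec N_-$ as well. The harmonics $\s\neq1$ of $U^0$ give negligible contributions, by integration by parts in $y$ and $\kk L=N^\eta$. For $|x|\le N_-^\al$, the product of the three auxiliary envelopes is $\be^3(\Phi(y)+O(N^{-2\eta/3}))$. By \eqref{U1}, \eqref{thsize}, and Lemma \ref{LEM:lap}, we obtain
\[
\Gamma(x)=c^{-1}\be^3\rho^{1/2}\,\cI\,\theta_j\big(\zeta+O(N^{-\eta/2})\big),\qquad|x|\le N_-^\al .
\]
Inserting this into \eqref{main}, and using \eqref{gu} and the definition \eqref{theta} of $\theta_j$, we arrive at \eqref{seed}. This completes the proof of Proposition \ref{PROP:col}, and hence of Theorem \ref{TM:main}. \qed

\end{document}
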